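\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bG}{\mathbb G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\newcommand{\cL}{\mathcal L}
\newcommand{\oB}{\overline B}
\newcommand{\Mgb}{\overline{\mathcal M}_g}
\newcommand{\even}{\mathrm{even}}
\newcommand{\odd}{\mathrm{odd}}
\newcommand{\ii}{\mathrm i}
\newcommand{\fc}{\mathfrak c}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title[Minimal even spin strata in every genus]{The Kodaira dimension of the minimal even spin strata in every genus}
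\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The even spin component of the stratum of Abelian differentials with a single zero was known to be uniruled for $g\le 9$, and of general type for $g=31$ and $g\ge 33$. We settle all remaining genera: the component is uniruled for $g\le 12$ and of general type for $g\ge 13$. We also show that the odd spin component is uniruled for $g\le 11$. The main tools are boundary estimates for Weierstrass divisors, a refined extension criterion for pluricanonical forms, and a dimension count in Pinkham's compactification.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The minimal stratum $\bP\Omega\mathcal M_{g,1}(2g-2)$ is the moduli space of pairs $(X,z)$, where $X$ is a smooth complex curve of genus $g$ and $(2g-2)z$ is a canonical divisor. It has dimension $2g-1$. For $g\ge4$ it has three connected components \cite{KZ}. One is hyperelliptic and rational. The other two, the odd and the even spin component, are distinguished by the parity of $h^0(X,(g-1)z)$.

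The aim of this paper is to find the genus at which the even spin component changes its birational type. Both spin components are uniruled for $g\le9$, by work of Barros and Bud \cite{Barros,Bud}. Chen, Costantini and M\"oller \cite{CCM} proved that the odd one is of general type for $g\ge13$. For the even one, Bud, Chen and M\"oller \cite{BCM} obtained general type for $g=31$ and $g\ge33$. They expected that a computer search would lower the bound to about $19$, and they left open where the transition takes place. Our main result answers this question.

\begin{theorem}\label{thm:even}
Let $g\ge4$. The coarse moduli space $\bP\Omega\mathrm M_{g,1}(2g-2)^{\even}$ is uniruled for $g\le12$ and of general type for $g\ge13$.
\end{theorem}

\medskip
\paragraph{\textbf{Methods of the proof}}
For general type we follow \cite{CCM,BCM} and combine a Weierstrass divisor with a divisor pulled back from $\Mgb$. The Weierstrass divisor is, up to boundary components, the divisor $W^+$ of \cite{BCM}. We realize it as a Pl\"ucker coordinate of the Hodge bundle and add three ingredients. First, we improve the known bounds on its boundary multiplicities (Proposition~\ref{prop:vanishing}). Second, we construct another effective divisor, which vanishes more strongly along the boundary divisor $D_*$ of two elliptic curves meeting in $g-1$ points (Proposition~\ref{prop:effective}). It is needed for $g=13$ and $g=14$. Third, we replace the compensation divisor for non-canonical singularities from \cite{CCM}, which is a sum over all edges of a level graph, by conditions governed by the largest enhancement (Proposition~\ref{prop:extension}). The resulting inequalities can be checked by hand.

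For uniruledness we use Pinkham's compactification by integral curves with a fixed Weierstrass semigroup \cite{Pinkham}. We show that for $g\le12$ its boundary consists of nodal curves in codimension one. The canonical class of this model is then $2g(g-12)\psi$. This class is negative for $g\le11$. For $g=12$ it is trivial, but the resulting pluricanonical form has a pole along $D_*$.

\medskip
\paragraph{\textbf{The odd spin components}}
The second half of the argument applies to both parities.

\begin{theorem}\label{thm:odd}
The coarse moduli space $\bP\Omega\mathrm M_{g,1}(2g-2)^{\odd}$ is uniruled for $4\le g\le11$.
\end{theorem}

The cases $g=10$ and $g=11$ were left open in \cite{CCM}. The only component of a minimal stratum whose Kodaira dimension remains unknown is thus the odd one in genus $12$. We do not decide that case.

\section{The multi-scale compactification of the minimal stratum}\label{sec:MS}

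This section fixes notation and states the results we need from \cite{BCGGM,CMZ,CCM}. Let $B$ be the stack $\bP\Omega\mathcal M_{g,1}(2g-2)^{\even}$ and $\oB$ its compactification by multi-scale differentials. This is a smooth Deligne--Mumford stack with normal crossing boundary and projective coarse moduli space. Divisor classes have rational coefficients.

\medskip
\paragraph{\textbf{Boundary divisors}}
The boundary consists of the horizontal divisor $D_h$ and of vertical divisors, which are indexed by two-level graphs $\Gamma$ with enhancements (prongs) $p_e\ge1$. The letter $D$ always denotes an irreducible vertical boundary divisor, and $\Gamma$ denotes its graph.

By stability, every vertex of a level graph carries either $z$ or an edge going down. So the lowest level is a single vertex. For a two-level graph let $g^\bot$ be the genus of this vertex, $v^\top$ the number of top vertices and $n$ the number of edges. Put
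\[
\ell=\operatorname{lcm}(p_e),\quad p_\Gamma=\max_e p_e,\quad P=\sum_e p_e,\quad
P_{-1}=\sum_e\frac1{p_e},\quad P_{-1}^{\odd}=\sum_{p_e\ \odd}\frac1{p_e}.
\]
Computing the degree of the bottom differential gives
\begin{equation}\label{eq:b}
b:=2g-2-P=2g^\bot-2+n\ \ge0 .
\end{equation}
We call $\Gamma$ a \emph{banana} if $b=0$, that is, if $g^\bot=0$ and $n=2$. A banana has $p_\Gamma\ge g-1$.

If all $p_e$ are odd, the spin parity of a smoothing is the sum of the parities of the vertices. Indeed, the parity is the Arf invariant of a quadratic form \cite{KZ,Boissy}. This form takes the value $p_e+1\equiv0 \pmod 2$ on the vanishing cycle of $e$, so its Arf invariant can be computed on the homology of the normalization.

\medskip
\paragraph{\textbf{Local coordinates}}
We use the charts of \cite{BCGGM} as described in \cite[Section~2.2]{CCM}. Consider a point of $\oB$ with stable curve $(X,z)$. Number its levels $0,\dots,L$ from the top, and let $\omega_i$ be the differential on level $i$. For a vertex $u$, let $Z_u\subset X_u$ consist of the upper ends of vertical edges, together with $z$ if $z\in X_u$. Let $\Pi_u$ consist of the other special points, which are the poles. Let
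\[
V_i\ \subset\ \widetilde V_i=\bigoplus_{u\text{ on level }i}H^1(X_u\setminus\Pi_u,Z_u;\bC)
\]
be cut out by the matching of residues at horizontal nodes and by the global residue condition. This subspace is defined over $\bQ$.

Locally $\oB=[\cU/G]$ with $G$ finite. Coordinates on $\cU$ are given by affine coordinates on each $\bP V_i$ near $[\omega_i]$, a smoothing parameter for each horizontal node, and a parameter $t_i$ for the passage from level $i-1$ to level $i$. The hypersurface $t_i=0$ belongs to a divisor $D_i$, with graph $\Gamma_i$ and least common multiple $\ell_i$. Up to a unit, a vertical node $e$ has smoothing parameter $\prod t_i^{\ell_i/p_e}$, the product running over the passages crossed by $e$. The differential $\omega_i$ is the limit of $\omega/(t_1^{\ell_1}\cdots t_i^{\ell_i})$.

An element $\gamma\in G$ induces an automorphism $\tau$ of $(X,z)$ that preserves the levels and rescales each $\omega_i$. On $\{t_1=\dots=t_L=0\}$ it acts through $\tau$. If $L=0$, then $\tau$ determines $\gamma$.

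\medskip
\paragraph{\textbf{The canonical class}}
Let $\psi$ be the cotangent class at $z$. Let $\lambda_1$, $\delta$ and $\kappa_1=12\lambda_1-\delta$ be pulled back from $\Mgb$, where $\delta$ is the total boundary.

\begin{prop}[{\cite[Theorem~1.1]{CMZ}, \cite[Section~6]{CCM}}]\label{prop:classes}
On the stack $\oB$, and likewise on the odd spin component,
\begin{gather}
K_{\oB}+\sum_D D=2g(2g-1)\psi-D_h-\sum_D\ell(P+v^\top)D,\label{eq:K}\\
\kappa_1=4g(g-1)\psi-\sum_D\ell P\,D,\qquad \delta=D_h+\sum_D\ell P_{-1}D.\label{eq:kappa}
\end{gather}
\end{prop}

The references write these relations with the class $\xi=(2g-1)\psi-\sum\ell D$ and with the dimension $N^\top=P+v^\top$ of the top level. The class $\kappa_1$ is ample on $\Mgb$ and $\oB\to\Mgb$ is generically finite onto its image. Hence $\kappa_1$ and $\psi$ are big on $\oB$.

\medskip
\paragraph{\textbf{Pullback divisors}}
For odd $g$ the Brill--Noether divisor on $\Mgb$ has class proportional to $6\lambda_1-\frac{g+1}{g+3}\delta_0-\cdots$. For even $g$ the Hurwitz divisor has class proportional to $6\lambda_1-\frac{3g^2+12g-6}{(g+8)(3g-1)}\delta_0-\cdots$. In both cases the other $\delta_i$ are subtracted with larger coefficients than $\delta_0$. For $g\ge13$ their pullbacks to $\oB$ are effective, by \cite[Lemmas~6.7 and~6.8]{CCM}; see also \cite[Lemmas~2.3 and~2.4]{BCM}. Rewriting these classes in terms of the big class $\kappa_1$ gives the following.

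\begin{lemma}\label{lem:big}
Let $g\ge13$. Put $\rho_g=3$ for odd $g$ and $\rho_g=\frac{19g-8}{3g+4}$ for even $g$. If $(g-1)c>g+\rho_g$, then $c\kappa_1-\delta$ is big on $\oB$.
\end{lemma}

\section{Weierstrass divisors and their boundary multiplicities}\label{sec:W}

In this section we construct two effective divisor classes on $\oB$ from the expansions of holomorphic differentials at $z$.

\subsection{Pl\"ucker coordinates}
Near the section $z$ of the universal curve there is a fibre coordinate $t$ in which the lowest level differential is a multiple of $t^{2g-2}dt$. It is unique up to a unit on the base. Expanding $\eta=\sum_{j\ge1}c_j(\eta)t^{j-1}dt$ therefore defines maps $c_j$ from the Hodge bundle $\cH$ to the $j$-th power of the cotangent line. For a set $I$ of $g$ positive integers with sum $|I|$, the determinant $\pi_I=\bigwedge_{j\in I}c_j$ is a section of a line bundle of class $|I|\psi-\lambda_1$.

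By \cite{Bullock}, the gap sequence at $z$ of a general point of $B$ is
\[
I_0=\{1,\dots,g-2,\ g,\ 2g-1\},\qquad |I_0|=g(g+3)/2 .
\]
So $\pi_{I_0}\neq0$. By \eqref{eq:kappa} its class satisfies
\begin{equation}\label{eq:pi}
12\bigl(|I_0|\psi-\lambda_1\bigr)=2g(g+11)\psi-D_h+\sum_D\ell(P-P_{-1})D .
\end{equation}

\subsection{Vanishing along the boundary}
Let $Z$ be a top component of the general curve in $D$, with nodes $q_e$. For $0\ne\eta\in H^0(K_Z)$ put
\[
w(\eta)=\min_e\frac{\ord_{q_e}\eta+1}{p_e}\ \in(0,1].
\]
Let $\chi_Z$ be the sum of the values of $w$ on a basis adapted to the filtration by $w$, and let $\chi_D=\sum_Z\chi_Z$. These weights appear in the Weierstrass filtration of Yu and Zuo \cite{YZ}, and as weights of Gorenstein singularities in the work of Chen and Yu \cite{CY}. The next proposition sharpens, for the minimal stratum, the estimates obtained by twisting in \cite[Section~7]{CCM}.

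\begin{prop}\label{prop:vanishing}
Every $\pi_I$ vanishes along $D$ to order at least $\ell\chi_D$. Moreover
\begin{equation}\label{eq:chi}
\chi_D\ \ge\ v^\top+\frac{P-P_{-1}^{\odd}}8+\frac{\epsilon_\Gamma}{p_\Gamma},
\end{equation}
where $\epsilon_\Gamma=1$ if $v^\top=1$, $g^\bot=0$ and all $p_e$ are odd, and $\epsilon_\Gamma=0$ otherwise. If $\epsilon_\Gamma=1$, then $p_\Gamma\ge3$.

If $v^\top=1$ and the top level lies in the hyperelliptic component of a stratum of type $(2g'-2)$ or $(g'-1,g'-1)$, then $\chi_D\ge(P+2)/4$.
\end{prop}

In the last case we say that $D$ has \emph{hyperelliptic top}.

\begin{proof}
Take a disc with coordinate $s$ that is transversal to $D$ at a general point, and let $\mathcal X$ be the family of curves over it. By the normal form theorem \cite[Section~4]{BCGGM}, the node $e$ has coordinates with $x_ey_e=s^{\ell/p_e}$ and
\[
\omega=\bigl(x_e^{p_e}+s^\ell r_e(s)\bigr)\,dx_e/x_e .
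\]
Remove the sets $|x_e|\le\varepsilon$ from a neighbourhood of $Z$ in $\mathcal X$, and glue in discs with coordinate $x_e$. This gives a family of smooth curves deforming $Z$, with sections $q_e=\{x_e=0\}$. Modulo $s^\ell$, the form $\omega$ is holomorphic on this family and has divisor $\sum(p_e-1)q_e$. So we get a map from $\operatorname{Spec}\bC[s]/(s^\ell)$ to the stratum of $Z$, whose natural scheme structure is smooth \cite{Pol06}.

Since $Z$ is general, the spaces $H^0(K-\sum m_eq_e)$ form vector bundles on this stratum near $Z$. Hence any $\eta\in H^0(K_Z)$ of weight $w$ extends modulo $s^\ell$, with expansions
\[
\sum_{j\ge wp_e}a_{e,j}(s)\,x_e^j\,dx_e/x_e .
\]
We read these expansions as sections of the relative dualizing sheaf of $\mathcal X$ near the nodes. Where $y_e\ne0$ they are divisible by $s^{\ell w}$. Extension by zero thus gives a global section modulo $s^{\ell w}$. As $\cH$ commutes with base change, it lifts to a section of $\cH$ that is divisible by $s^{\ell w}$ near $z$. The lifts of adapted bases for all $Z$ form part of a basis of $\cH$. This proves the first claim.

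Let $F(x)=h^0(K_Z-\sum\lfloor xp_e\rfloor q_e)$ be the number of weights larger than $x$, so that $\chi_Z=\int_0^1F$. For almost all $x\in(0,1)$, Riemann--Roch gives
\[
F(x)-F(1-x)=\sum_e\Bigl(\frac{p_e-1}2-\lfloor xp_e\rfloor\Bigr).
\]
Integrating over $(0,\frac12)$, with sums over the edges at $Z$, we get
\[
\chi_Z=\sum_{p_e\ \odd}\frac{p_e^2-1}{8p_e}+\sum_{p_e\ \even}\frac{p_e}8+2\int_{1/2}^1F .
\]
We have $F\ge1$ on $(0,1)$, which proves \eqref{eq:chi} when $\epsilon_\Gamma=0$. If $\epsilon_\Gamma=1$, the rational bottom vertex is even. So the effective theta characteristic $\sum\frac{p_e-1}2q_e$ is even as well. Hence $p_\Gamma\ge3$, and $F\ge2$ on $(\frac12,\frac12+\frac1{2p_\Gamma})$.

For a hyperelliptic top the weights are $(2j-1)/(2g'-1)$ or $j/g'$, with $1\le j\le g'$. Their sum is $(P+1)^2/(4P)$ or $(P+2)/4$ respectively.
\end{proof}

\subsection{Graphs with an elliptic top level}
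Suppose that $v^\top=1$ and all $p_e=1$. Then the top is an elliptic curve, $\ell=\chi_D=1$ and $n=g-g^\bot$. The top is odd, so $(g-1)z-\sum q_e$ is an odd theta characteristic on the bottom curve $Y$. We write $D_*$ for the sum of the divisors $D$ of this kind with $g^\bot=1$.

\begin{lemma}\label{lem:limit}
Let $Y$ be a smooth curve of genus $1$ or $2$, and let $dx$ be a holomorphic differential on $Y$ with divisor $2\theta$. Let $z\notin\theta$, and let $f$ be a function with divisor $\sum q_e+\theta-(g-1)z$, where the points $q_e$ and $z$ are distinct. Attaching an elliptic curve at the points $q_e$ gives a boundary point of $\oB$. If $s$ is a local equation of the boundary there, the values of the sections $\pi_I/s$ at this point are the Pl\"ucker coordinates of
\[
V=\bC\,\frac{dx}{f^2}\ \oplus\ \frac{dx}f\,H^0\bigl(Y,\theta+(g-1)z\bigr),
\]
and the value of $\pi_{I_0}/s$ is nonzero. In particular $D_*\ne0$, and $\pi_{I_0}$ vanishes along $D_*$ to order exactly one.
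\end{lemma}

\begin{proof}
The bottom differential is $dx/f^2$. The global residue condition holds by the residue theorem, so we have a boundary point of the minimal stratum, and it has even parity.

On the nodal curve, restriction of stable differentials to $Y$ has kernel $\bC\omega$. Its image is therefore all of $H^0(K_Y+\sum q_e)$, which is the second summand of $V$. Since $\omega/s$ restricts to $dx/f^2$, this identifies the values of $\pi_I/s$.

We have $h^0(\theta+mz)=m$ for $m\ge1$. So the vanishing orders of $V$ at $z$ are $0,\dots,g-3,g-1,2g-2$, and $\pi_{I_0}/s\ne0$. In particular the nearby smooth curves are not in the hyperelliptic component.
\end{proof}

\begin{prop}\label{prop:effective}
Let $g\ge7$ and $W=|I_0|\psi-\lambda_1-\sum_D\ell\chi_DD$. The classes $W$ and $5W+5\psi-D_*$ are effective.
\end{prop}

\begin{proof}
The claim for $W$ follows from Proposition~\ref{prop:vanishing}.

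Let $V\subset\bC[[t]]dt$ be a $g$-dimensional space that contains $\omega=t^{2g-2}dt$ and has vanishing orders $j-1$, $j\in I_0$. Choose $\alpha=t^{g-1}dt+\cdots$ and $\beta=t^{g-3}dt+\cdots$ in $V$. Define a coordinate $x=t+\cdots$ by $dx=\alpha^2/\omega$, and put
\[
\sigma(V)=\text{the coefficient of }x^3\text{ in }\beta/\alpha=x^{-2}+\cdots .
\]
Other choices multiply $\alpha$ by $1+O(t^{g-1})$ and add to $\beta$ a combination of $\alpha$ and $\omega$. As $g-1>5$, they do not change $\sigma$.

Take $\alpha$ and $\beta$ from the reduced echelon basis of $V$. Their non-leading coefficients are ratios $\pm\pi_I/\pi_{I_0}$, which have weight $|I|-|I_0|\ge1$ under rescaling of $t$. The function $\sigma$ is a polynomial of weight $5$ in these ratios, so it has degree at most $5$. Hence $\Sigma=\pi_{I_0}^5\sigma$ is a form of degree $5$ in the $\pi_I$. It is a section of class $5(|I_0|\psi-\lambda_1)+5\psi$ on $\oB$, and it vanishes along each $D$ to order at least $5\ell\chi_D$.

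For the spaces in Lemma~\ref{lem:limit} we may take $\alpha=dx/f$. The two meanings of $x$ then agree up to scaling, and $\beta/\alpha$ is a non-constant element of $H^0(\theta+2z)$.

In genus one this element is $\wp(x)$, which is even, so $\sigma=0$. Thus $\Sigma$ vanishes along $D_*$ to order at least $6$.

In genus two take the curve $y^2=1+u^5$ with $z=(0,1)$, $\theta=\infty$ and $dx=du/y$. A function $f$ as in the lemma exists, because $|(g-1)z-\theta|$ is base point free. We have $u=x+x^6/12+\cdots$, and $\beta/\alpha$ can be taken proportional to
\[
\frac{1+y}{u^2}=\frac2{x^2}+\frac{x^3}6+\cdots .
\]
So $\Sigma$ is not identically zero on $\oB$.
\end{proof}

\section{Extending pluricanonical forms}\label{sec:ext}

The coarse space of $\oB$ can have non-canonical singularities. We prove a variant of the extension criterion \cite[Proposition~1.3]{CCM} that is adapted to the minimal stratum.

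\begin{prop}\label{prop:extension}
Let $g\ge13$, and let $a_D$ be rational numbers such that
\begin{itemize}
\item[(a)] $a_D\ge4$ if $v^\top\ge2$, or $P\le4$, or $D$ has hyperelliptic top,
\end{itemize}
and such that for $v^\top=1$ the following hold:
\begin{itemize}
\item[(b)] $a_D\ge \frac{4b}{5(g-1)}$;
\item[(c)] $a_D\ge1$ if $p_\Gamma=1$, $\ a_D\ge\frac5{3p_\Gamma}$ if $\Gamma$ is a banana, and $a_D\ge\frac2{p_\Gamma}$ otherwise;
\item[(d)] $a_D\ge\frac4{p_\Gamma}$ if $n=1$.
\end{itemize}
Then every section $\eta$ of $m(K_{\oB}+\sum D)$ that vanishes along each $D$ to order at least $m\ell a_D$ is a regular pluricanonical form on a desingularization of the coarse space.
\end{prop}

\begin{proof}
We have $\ell a_D\ge1$, so $\eta$ is regular on the stack. We begin with the usual Reid--Tai reduction, compare \cite{HM}. Let $F$ be a prime divisor over $\cU/G$, and let $\widetilde F$ be a divisor over $\cU$ lying above it, with ramification index $d$. Then
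\begin{equation}\label{eq:RH}
d\,(m+\ord_F\eta)=m+\ord_{\widetilde F}\eta .
\end{equation}
If $d=1$, then $\ord_F\eta\ge0$. Otherwise some $\gamma\in G$ fixes $\widetilde F$ pointwise and acts on its conormal direction by $e^{2\pi\ii/d}$. Choose coordinates $x_j$, including the $t_i$ up to units, with $\gamma^*x_j=e^{2\pi\ii r_j}x_j$ and $0\le r_j<1$. Then $\ord_{\widetilde F}x_j\ge dr_j$. Since $\bigwedge d\log x_j$ has at most a simple pole along $\widetilde F$, we get
\[
m+\ord_F\eta\ \ge\ m(\age+S),\qquad S=\sum_{i=1}^Lh_i\,a_{D_i}.
\]
Here $h_i$ is $\ell_i$ times the exponent $r_j$ of $t_i$, and $\age$ is the sum of the $r_j$ over all coordinates \emph{other than} the $t_i$.

It remains to show that $\age+S\ge1$ for every $\gamma\ne1$. Suppose that $\age+S<1$. We move to a general point of the fixed locus of $\gamma$. There all $h_i$ are positive, and $\gamma$ has no eigenvalue $1$ on the horizontal node parameters.

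\smallskip
\emph{Step 1: the eigenvalues on the levels.}
Write $\tau^*\omega_i=\zeta_i\omega_i$. After replacing $\tau$ by its inverse if necessary, each eigenvalue $\mu$ of $\tau$ on $V_i$ contributes $r(\mu)\in[0,1)$ to the age, where $\mu/\zeta_i=e^{2\pi\ii r(\mu)}$. The eigenvalues on $V_i$ are stable under Galois conjugation. A pair $\mu,-\mu$ contributes at least $\frac12$.

Let $\zeta_i$ have order $o$. The sum of the primitive $o$-th roots of unity has absolute value at most $1$. Summing over these roots gives
\[
\varphi(o)-1\le\Bigl|\sum(1-e^{2\pi\ii r(\mu)})\Bigr|\le2\pi\sum r(\mu)<2\pi,
\]
so $\varphi(o)\le6$. For $o=8,12$ there are two pairs $\pm\mu$. For $o=5,10$ the $r(\mu)$ are four distinct multiples of $\frac15$. For $o=7,14,9,18$ they are six distinct multiples of $\frac17$ or of $\frac19$. All these cases give $\age\ge1$. Hence $o\in\{1,2,3,4,6\}$.

Call level $i$ \emph{real} if $\zeta_i=\pm1$, and \emph{complex} otherwise. For every eigenvalue $\mu$ we have $e^{2\pi\ii(r(\mu)+r(\bar\mu))}=\zeta_i^{-2}$. On a real level a non-real pair would therefore contribute $1$, so all eigenvalues are $\pm1$. On a complex level $r(\mu)+r(\bar\mu)\ge\frac13$, so
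\begin{equation}\label{eq:age}
\age\ \ge\ \frac16\sum_{i\text{ complex}}\dim V_i .
\end{equation}
Thus a complex level has $\dim V_i\le5$. As $\zeta_i$ and $\bar\zeta_i$ occur on it, all its eigenvalues have order $1,2,3,4$ or $6$.

An orbit of $j$ horizontal nodes contributes at least $(j-1)/2$, so $j\le2$. Comparing residues gives $\zeta_i^j=\pm1$. On a complex level this forces $j=2$ and $\zeta_i=\pm\ii$, and then $\age\ge1$. So complex levels have no horizontal nodes.

\smallskip
\emph{Step 2: no $D_i$ is as in \textup{(a)}.}
We have $e^{2\pi\ii h_i}=(\zeta_{i-1}/\zeta_i)^{\pm1}$, so $12h_i\in\bZ$. Suppose $a_{D_i}\ge4$. Then $h_i<\frac14$. If $h_i=\frac16$, one of the two levels is complex and $\age\ge\frac13$. If $h_i=\frac1{12}$, both are complex and one of them has $\zeta=\pm\ii$, so $\age\ge\frac56$. In both cases $\age+S\ge1$.

So the part of $X$ above each passage is connected, and the global residue condition follows from the residue theorem. Also the top level is real. Otherwise it has no horizontal nodes, and $\dim V_0$ equals $P(\Gamma_1)+1\ge6$, or $2g$ if $L=0$.

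\smallskip
\emph{Step 3: the order of $\tau$.}
Let $n_u$ be the number of special points on $X_u$, and put $d_u=2g_u-2+n_u>0$. The summand of $\widetilde V_i$ belonging to $u$ is nonzero, and it has dimension $d_u$ if $u$ has a pole. It has a filtration with quotients $\widetilde H^0(Z_u)$, $H^1(X_u)$ and $\widetilde H_0(\Pi_u)$. So an automorphism acting trivially on $\widetilde V_i$ fixes all special points of level $i$ and is the identity on that level.

The quotient $\widetilde V_i/V_i$ embeds in the permutation representation on the horizontal nodes. Hence $\tau^2$ is the identity on every real level. The contribution of the real levels to the age, including their horizontal nodes, thus lies in $\frac12\bZ$. Moreover the order $k$ of $\tau$ divides $12$, and
\begin{equation}\label{eq:k}
\age\ge\tfrac13\ \text{ if }3\mid k,\qquad \age\ge\tfrac12\ \text{ if }4\mid k,\qquad \age\ge\tfrac56\ \text{ if }k=12 .
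\end{equation}

Suppose $L=0$. Then $X$ is irreducible and $\tau$ is an involution. Every orbit of nodes has an invariant smoothing direction, so $X$ is smooth by our choice of point. The eigenspaces of $\tau$ on $H^1(X)$ have even dimension, so $\age<1$ forces $\tau$ to be a hyperelliptic involution. This is impossible on $B$. Hence $L\ge1$.

For a vertical edge $e$ let $\nu_e=\sum h_i/p_e>0$, summed over the passages crossed by $e$. Then $\gamma$ multiplies the smoothing parameter of $e$ by $e^{2\pi\ii\nu_e}$. Therefore
\begin{equation}\label{eq:nu}
j\nu_e\in\bZ\quad\text{whenever $\tau^j$ is the identity on both components adjacent to $e$.}
\end{equation}
From now on fix an edge $e$ whose prong $p$ is the largest in the level graph. By (c) we have $S\ge\nu_e\ge1/k$. In particular $k>1$.

\smallskip
\emph{Step 4: the real levels.}
If the real levels contributed $\frac12$ to the age, then $4\nmid k$. We would get $\age+S\ge\frac12+\frac12$ for $k=2$, and $\age+S\ge\frac56+\frac16$ for $k=3,6$. So they contribute nothing. Hence there are no horizontal nodes, and $\tau$ acts by the scalar $\zeta_i$ on $V_i=\widetilde V_i$ for every real level.

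If $\zeta_i=1$, then $\tau$ is the identity on level $i$. If $\zeta_i=-1$, then $\tau$ preserves each $X_u$ on that level, acts by $-1$ on $H^1(X_u)$, and is transitive on each of $Z_u$ and $\Pi_u$. These sets then have at most two points. In particular $\zeta_0=-1$ would give $D_1$ a hyperelliptic top. So $\tau$ is the identity on the top level.

Suppose $p=1$. The bottom vertex has $P(\Gamma_L)$ poles, and $5\le P(\Gamma_L)\le g$. So $\dim V_L=2g-1-P(\Gamma_L)\ge6$. The bottom level is therefore real, and $\zeta_L=1$. Every intermediate vertex is rational with a single pole. Going up level by level, we find that $\tau$ is the identity, a contradiction. Hence $p\ge2$. By (c), all $a_{D_i}$ are now at least $\frac5{3p}$, and at least $\frac2p$ unless $\Gamma_i$ is a banana.

\smallskip
\emph{Step 5: $S\ge2/k$.}
This follows from $\nu_e\ge1/k$ unless $e$ crosses a banana passage. In that case $e$ ends on a bottom vertex which is a sphere with three special points, and $p\ge g-1$. The passages crossed by $e$ contribute at least $\frac5{3k}$ to $S$.

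Let $u$ be the upper end of $e$. If $u$ is the top vertex, then $\tau$ fixes $e$ and is the identity on both ends. Then $\nu_e\ge1$ and $S>1$. So $u$ is not the top vertex. Let $e'$ be an edge arriving at $u$ from above whose prong $p'$ is maximal. The degree of the differential on $X_u$ gives
\begin{equation}\label{eq:balance}
\sum_{\text{edges leaving $u$ downwards}}p_\bullet\ =\ d_u+\sum_{\text{edges arriving at $u$}}p_\bullet .
\end{equation}
At most $d_u+1$ edges arrive, so $p\le d_u+(d_u+1)p'\le 2d_up'+p'$.

The passages crossed by $e'$ lie above $u$. They have $b\ge d_u$, and their $h_i$ add up to at least $p'/k$. If $p'\ge p/6$, they contribute at least $\frac{p'}k\cdot\frac2p\ge\frac1{3k}$. Otherwise $d_up'\ge\frac5{12}(g-1)$, and by (b) they again contribute at least $\frac1{3k}$. This proves $S\ge2/k$.

\smallskip
\emph{Step 6: the case $k=6$.}
By Step 5 and \eqref{eq:k}, only $k=6$ is left, with $\age<\frac23$ and $S<\frac23$. By \eqref{eq:age} there is exactly one complex level $i$, and $\dim V_i\le3$. All edges at this level have their other end on a real level. So $\tau^2$ fixes all special points of level $i$, while it acts non-trivially on each component. These components thus have positive genus. Hence the level is a single vertex $u$ of genus one, with two or three special points.

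If there are three, the eigenvalues on $V_i$ are $\zeta_i,\bar\zeta_i,\zeta_i^3$. Indeed, $\tau|_{X_u}$ either has order $3$ and fixes all three points, or has order $6$ and swaps two of them. This gives $\age\ge1$. So there are two special points. Both are fixed, and $\tau|_{X_u}$ has order $3$.

Let $H=\sum h_i$. From $\frac5{3p}H\le S<\frac23$ we get $H<\frac25p$. So $\nu_e\in\{\frac16,\frac13\}$, and $e$ is adjacent to $u$ by \eqref{eq:nu}. If $e$ were the only edge at the bottom vertex, it would cross only the last passage, and (d) would give $S\ge\frac23$. So it is not, and in particular $u$ is not the bottom vertex.

By \eqref{eq:balance} and the maximality of $p$, the edge $e$ leaves $u$ downwards and the edge arriving at $u$ has prong $p-2$. Since $\zeta_i\ne1$, we have $3\nmid p$, so $p\ge4$.

If $\nu_e=\frac13$, then $H\ge\frac p3+\frac{p-2}6\ge\frac5{12}p$. If $\nu_e=\frac16$, then the lower end $u'$ of $e$ lies on a level with $\zeta=-1$. By Step 4, $e$ is its only pole, so $u'$ is not the bottom vertex. At most two edges leave $u'$, and one of them has prong larger than $p/2$. Both ends of that edge are on real levels, so $H\ge\frac p6+\frac p4=\frac5{12}p$. In both cases we contradict $H<\frac25p$.
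\end{proof}

\section{Certifying general type}\label{sec:gentype}

Let $g\ge13$. Given parameters $y$ and $\vartheta$, put
\[
x=\frac{2g\vartheta}5,\qquad A=\frac{12y-1+\vartheta}{2g-2},\qquad Q=\frac{3y}2-1,\qquad R=A-Q,
\]
and define $c$ by $2(1-y)(g-1)c=2g-1-y(g+11)-\vartheta$. By \eqref{eq:K}, \eqref{eq:kappa} and \eqref{eq:pi},
\begin{equation}\label{eq:decomp}
\begin{aligned}
K_{\oB}+\sum_DD={}&(12y-5x)W+x(5W+5\psi-D_*)\\
&+(1-y)(c\kappa_1-\delta)+\sum_D\ell a_DD,
\end{aligned}
\end{equation}
where
\begin{equation}\label{eq:aexact}
a_D=12y\chi_D-v^\top-\bigl(A+\tfrac32y\bigr)P+P_{-1}+x_D .
\end{equation}
Here $x_D=x$ if $D\subset D_*$, and $x_D=0$ otherwise. Inserting \eqref{eq:chi} and \eqref{eq:b} gives
\begin{equation}\label{eq:a}
a_D\ge(12y-1)(v^\top-1)+Ab-\vartheta-QP_{-1}^{\odd}+\sum_{p_e\ \even}\frac1{p_e}+\frac{12y\,\epsilon_\Gamma}{p_\Gamma}+x_D .
\end{equation}
The hypothesis of Lemma~\ref{lem:big} is equivalent to
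\begin{equation}\label{eq:bigcond}
y(g-12)-\vartheta>(1-y)(2\rho_g+1).
\end{equation}
We choose the parameters as follows.
\[
\begin{array}{c|c|c|c|c}
g&y&\vartheta&Q&(g-1)R\\\hline
13&0.88&1/36&0.32&0.9538\ldots\\
14&0.862&1/36&0.293&0.8768\ldots\\
15,\dots,18&0.76&0&0.14&\ge1.68\\
\ge19&2/3&0&0&3.5
\end{array}
\]

\begin{lemma}\label{lem:numbers}
These parameters satisfy \eqref{eq:bigcond}, and the numbers $a_D$ satisfy the hypotheses of Proposition~\ref{prop:extension}.
\end{lemma}

\begin{proof}
For $g=13,14,15,16$, inequality \eqref{eq:bigcond} reads $0.852\ldots>0.84$, $1.696\ldots>1.686$, $2.28>1.68$ and $3.04>2.97\ldots$. For $g\ge17$ it follows from $2\rho_g+1<41/3$.

In all cases $y\ge\frac23$, $A\le\frac25$, $0\le\vartheta\le x\le2Q$ and $(g-1)R\ge\frac45$. For (b) it is therefore enough to show $a_D\ge Rb$. We write $p=p_\Gamma$.

\emph{Condition \textup{(a)}.} If $v^\top\ge2$, then $n\le b+2$ and \eqref{eq:a} give $a_D\ge12y-1-\vartheta-2Q\ge4$. If $v^\top=1$ and $P\le4$, then $a_D\ge12y-1-4A-4Q=6y+3-4A\ge4$. For a hyperelliptic top with $P\ge5$, equation \eqref{eq:aexact} and Proposition~\ref{prop:vanishing} give $a_D\ge6y-1+(\frac32y-A)P\ge4$.

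From now on $v^\top=1$.

\emph{Condition \textup{(d)}.} If $n=1$, then $b\ge1$ and $b+p=2g-2$. So $bp\ge2g-3$. Since $(A-\vartheta)(2g-2)\ge7$, we get $p\,a_D\ge(A-\vartheta)(2g-3)-Q\ge4$.

\emph{Conditions \textup{(b)} and \textup{(c)} when some prong is even or $g^\bot=0$.} Here $p\ge2$, by Proposition~\ref{prop:vanishing}. We claim that
\begin{equation}\label{eq:claim}
a_D\ge Rb+\frac5{3p}.
\end{equation}
The number of even prongs is even. Suppose there are two even prongs $p_1\le p_2$. Then at most $n-2\le b$ prongs are odd, so $a_D\ge Rb+\frac1{p_1}+\frac1{p_2}-\vartheta$. We have $\vartheta\le\frac1{3p_1}$, because $p_1\le12$ when $g\le14$. This gives \eqref{eq:claim}.

Otherwise $\epsilon_\Gamma=1$, $P_{-1}^{\odd}\le b+1+\frac1p$ and $p\le2g-3$. Then \eqref{eq:claim} follows from
\[
12y-Q-\tfrac53\ \ge\ (2g-3)(Q+\vartheta).
\]
In the four rows of the table the left side exceeds $8.5$, $8.3$, $7.3$, $6.3$, and the right side is at most $8$, $8.1$, $4.7$, $0$.

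Inequality \eqref{eq:claim} gives (b), and it gives (c) for bananas. If $b\ge1$, then $n\le3b$ and $2g-2=P+b\le\frac72bp$. So $Rb\ge\frac{16}{35p}>\frac1{3p}$, and (c) follows.

\emph{Conditions \textup{(b)} and \textup{(c)} when all prongs are odd and $g^\bot\ge1$.} Here $n\le b$. Suppose $p=1$. Then $b=g-2+g^\bot$ and
\[
a_D\ge Rb+2Q(g^\bot-1)+x_D-\vartheta\ge Rb+x-\vartheta .
\]
This gives (b). It also gives (c), since $(g-1)R+x-\vartheta\ge1$. The tightest case is $g=14$, where this number is $1.004\ldots$.

Suppose $p\ge3$. We have $P_{-1}\le n-(P-n)/p$ and $(P-n)/p\ge\frac23$. Hence
\[
a_D\ge Rb+\bigl(Q-\tfrac32\vartheta\bigr)\frac{P-n}p\ \ge\ Rb .
\]
For $g\ge15$ we use $2g-2\le b(p+1)\le\frac43bp$ and get $p\,a_D\ge\frac32(g-1)R>2$. For $g=13,14$ we have $Q-\frac32\vartheta\ge\frac32R$, and so
\[
p\,a_D\ge\tfrac32R\,(2b+P-n)\ge3(g-1)R>2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:even} for $g\ge13$]
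We have $12y>5x\ge0$. So the first two terms on the right of \eqref{eq:decomp} are effective, by Proposition~\ref{prop:effective}. The third is big, by Lemmas~\ref{lem:big} and~\ref{lem:numbers}. Hence $K_{\oB}+\sum(1-\ell a_D)D$ is big. By Proposition~\ref{prop:extension}, the sections of its multiples are regular pluricanonical forms on a desingularization of the coarse space.
\end{proof}

\section{Gorenstein curves with a subcanonical point}\label{sec:Pinkham}

In this section and the next, $\oB$ is either of the two spin components. In the odd case the general gap sequence is $I_0=\{1,\dots,g-1,2g-1\}$ by \cite{Bullock}. Let $U\subset\oB$ be the complement of the vertical boundary and of the zero locus of $\pi_{I_0}$. By semicontinuity, $U$ consists exactly of the irreducible curves in $\oB$ with gap sequence $I_0$ at $z$.

\subsection{Pinkham's compactification}
Consider triples consisting of an integral projective curve $C$ of arithmetic genus $g$, a smooth point $z$ with gap sequence $I_0$, and a nonzero tangent vector at $z$. They have a fine moduli space $T$, which is an affine scheme of finite type \cite[Theorem~D]{Pol17}. Rescaling the tangent vector is a $\bG_m$-action that contracts $T$ to the point $0$ given by the monomial curve. This construction goes back to Pinkham \cite[Section~13]{Pinkham}; see also \cite{Stohr}. Since $2g-1$ is a gap, every such $C$ is Gorenstein with $\omega_C\cong\cO_C((2g-2)z)$.

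Let $T_0\subset T$ be the closure of the set of triples coming from $U$. It has dimension $2g$. Let $N$ be the normalization of the projective variety $(T_0\setminus0)/\bG_m$.

\begin{prop}\label{prop:codim}
For $g\le12$ the coarse space of $U$ is an open subset of $N$ whose complement has codimension at least two.
\end{prop}

Thus the boundary of this model is generically nodal. For other strata this property appears as a hypothesis in the slope estimates of \cite{CY}.

\subsection{Moduli of Gorenstein singularities}
Let $\widetilde\cO=\prod_{i=1}^r\bC[[t_i]]$, and let $\omega$ be a differential with a pole of order $c_i\ge1$ on the $i$-th branch. Write $\sum c_i=2\delta$; in this section $\delta$ is an integer. Put $\fc=\prod t_i^{c_i}\bC[[t_i]]$. The pairing $\langle a,a'\rangle=\sum\Res(aa'\omega)$ is non-degenerate on $E=\widetilde\cO/\fc$. Let $\cL$ be the variety of local subalgebras $O\subset E$ with $O=O^\perp$.

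Suppose $\omega$ generates the dualizing sheaf of a curve singularity with normalization $\widetilde\cO$. By Rosenlicht duality \cite[Chapter~IV]{Serre}, the singularity has conductor $\fc$ and delta invariant $\delta$, and its local ring is the preimage of a point of $\cL$.

If some $c_i$ equals $1$, say $c_1=1$, the singularity is a node. Indeed, $r\ge2$ because the residues add up to zero. The orthogonal complement of the maximal ideal of $O$ contains $O$ with codimension one. It also contains the idempotent $e_1$ and the monomial $t_2^{c_2-1}$, neither of which is orthogonal to $1$. So some element $e_1+\alpha t_2^{c_2-1}$ lies in $O$. It is a unit, which forces $r=2$ and $c_2=1$.

\begin{lemma}\label{lem:crimp}
If all $c_i\ge2$ and $\delta\le12$, then $\dim\cL\le2\delta-r-1$.
\end{lemma}

\begin{proof}
Put $p_i=c_i-1$ and give $t_i^j$ the weight $j/p_i$. This filters $\widetilde\cO$, and $\fc$ is the part of weight larger than $1$. Let $O$ be a general point of a component of $\cL$. Let $G\subset\prod\bC[t_i]$ be the associated graded algebra of its preimage in $\widetilde\cO$. Let $0<w_1\le\dots\le w_{\delta-1}\le1$ be the weights of the maximal ideal of $O$. We need two facts about them.

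(i) \emph{If $w_i+w_j\le1$, then $i+j\le\delta-1$.} We argue as in Clifford's theorem. A polynomial has finitely many factors with constant term $1$. So the multiplication map
\[
(1+G_{(0,w_i]})\times(1+G_{(0,w_j]})\to1+G_{(0,1]}
\]
has finite fibres. Now compare dimensions.

(ii) \emph{The intervals $(0,1)$, $(\frac15,\frac45)$ and $(\frac13,\frac23)$ contain at most $\delta-r$, $\frac35\delta$ and $\frac13\delta$ of the weights, respectively.} On the associated graded space of $E$ the pairing matches weight $w$ perfectly with weight $1-w$, and $G$ is isotropic. So in each interval $G$ has at most half the dimension of that space. The $i$-th branch has $p_i-1$ monomials in the first interval. It has $p_i-1-2\lfloor p_i/5\rfloor\le\frac35c_i$ in the second and $p_i-1-2\lfloor p_i/3\rfloor\le\frac13c_i$ in the third.

A tangent vector to the reduced variety $\cL$ at $O$ is a derivation $\phi\colon O\to E/O$. It is determined by the form $\beta(a,a')=\langle\phi a,a'\rangle$, which is alternating and satisfies $\beta(1,\cdot)=0$. Since $O$ is general, its intersections with the steps of the filtration have locally constant dimension, so $\phi$ respects the filtration. Hence $\beta(a,a')=0$ if the weights of $a$ and $a'$ add up to more than $1$.

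If there is no pair $i<j$ with $w_i+w_j\le1$, the component has dimension $0\le\sum p_i-1$, and we are done. Otherwise put
\[
m=\lfloor1/w_1\rfloor\ge2,\qquad h=\#\{j:w_j\le1-w_1\}\ge2 .
\]
Then $h\le\delta-2$ by (i), and $h\le\delta-r$ by (ii).

Let $a\in O$ have weight $w_1$. The powers $a,\dots,a^m$ have weights $w_1,\dots,mw_1$, so they are part of an adapted basis. We have $\beta(a^i,a^j)=i\beta(a,a^{i+j-1})$. The case $j=0$ shows that all these values vanish. This removes $\lfloor(m-1)^2/4\rfloor$ of the pairs of basis elements with total weight at most $1$. By (i), the dimension of the component is therefore at most
\[
h-1+\Theta-\Bigl\lfloor\frac{(m-1)^2}4\Bigr\rfloor,\qquad \Theta=\sum_{j=2}^h\min(j-2,\ \delta-2-j).
\]
It suffices to show $\Theta\le\delta+\lfloor(m-1)^2/4\rfloor$. We always have $\Theta\le\lfloor(\delta-4)^2/4\rfloor$. This is at most $\delta$ for $4\le\delta\le10$, so let $\delta\in\{11,12\}$.
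\begin{itemize}
\item If $m\ge5$, the same bound gives $\Theta\le\delta+4$.
\item If $m\in\{3,4\}$, then $w_1>\frac15$. So $h\le7$ by (ii), and $\Theta\le\delta+1$.
\item If $m=2$, then $w_1>\frac13$. So $h\le4$ by (ii), and $\Theta\le3$.\qedhere
\end{itemize}
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:codim}]
The coarse space of $U$ is normal and maps injectively and dominantly to $N$. By Zariski's main theorem this map is an open immersion. Every point of $N$ whose curve is smooth or nodal lies in the image. To see this, approach the point by an arc in $U$. The limit of the arc in $\oB$ has the same stable pointed curve, so it lies in $U$.

It remains to show that curves with a non-nodal singularity form a locus of dimension at most $2g-2$ in $T_0$. The tangent vector at $z$ determines a generator $\omega$ of $\omega_C$, and $\omega$ determines the vector up to finitely many choices. Fix the geometric genus $\tilde g$. For each singular point $q$ fix the number $r_q$ of branches and the pole orders, hence also $\delta_q$.

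The normalization with its differential lies in a meromorphic stratum of dimension $2\tilde g+\sum r_q-1$, see \cite{Boissy}. The residues over each $q$ add up to zero. These conditions are linear in period coordinates, with one relation among them, so they leave $2\tilde g+\sum(r_q-1)$ parameters. The curve $C$ is then determined by a point of $\prod\cL_q$. Since $g=\tilde g+\sum\delta_q$, the locus has dimension at most
\[
2g-\sum_q\bigl(2\delta_q-r_q+1-\dim\cL_q\bigr).
\]
A node contributes $1$ to the sum. Any other singularity contributes at least $2$, by Lemma~\ref{lem:crimp}.
\end{proof}

\section{Certifying uniruledness}\label{sec:uniruled}

On the even component, \eqref{eq:K} and \eqref{eq:pi} give
\begin{equation}\label{eq:KN}
K_{\oB}=2g(g-12)\psi+12\operatorname{div}(\pi_{I_0})-\sum_D\bigl(\ell(2P-P_{-1}+v^\top)+1\bigr)D .
\end{equation}
On the odd component $|I_0|$ is smaller by one, and the same formula holds with $2g(g-12)+12$ as the coefficient of $\psi$. As a check, take $g=4$ and even spin. Then $N$ is the weighted projective space $\bP(1,4,6,7,9,10,12,15)$ of deformations of the $E_8$ singularity, and its weights add up to $64=-2g(g-12)$.

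\begin{proof}[Proof of Theorem~\ref{thm:even} for $g\le12$ and of Theorem~\ref{thm:odd}]
We claim that $\oB$ carries a rational pluricanonical form $\eta$ that has no zeros on $U$ and has a pole along some divisor.

For $g\le11$ the coefficient of $\psi$ is negative for both parities, and the other terms of \eqref{eq:KN} are supported outside $U$. Since $\psi$ is big, it is represented by an effective divisor that meets $U$. This proves the claim for $g\le11$.

For $g=12$ and even spin, \eqref{eq:KN} gives a form without zeros or poles on $U$. Along $D_*$ we have $\ell=v^\top=1$ and $P=P_{-1}=11$, and $\pi_{I_0}$ vanishes to order exactly one by Lemma~\ref{lem:limit}. So the coefficient of $D_*$ is $12-13=-1$, and the claim holds here too.

Let $\widetilde N$ be a smooth projective model that dominates both $N$ and the coarse space of $\oB$. Write the divisor of $\eta$ on $\widetilde N$ as $E_+-E_-$, with $E_\pm$ effective and without common components. By \eqref{eq:RH}, passing to the coarse space creates no zeros and removes no poles. So $E_-\ne0$, and $E_+$ is exceptional over $N$ by Proposition~\ref{prop:codim}.

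We conclude by a standard argument, compare \cite{KL}. Suppose that $K_{\widetilde N}$ is pseudo-effective, and let $H$ be the pullback of an ample class on $N$. For every rational $\varepsilon>0$ the class $E_+-E_-+\varepsilon H$ is big, so it is represented by an effective $\bQ$-divisor $F$. Then $F+E_-$ is $\bQ$-linearly equivalent to $\varepsilon H+E_+$. As $E_+$ is exceptional, this forces $F\ge E_+$. Hence $\varepsilon H-E_-$ is effective for all $\varepsilon>0$, which is impossible because $E_-\ne0$.

So $K_{\widetilde N}$ is not pseudo-effective, and $\widetilde N$ is uniruled by \cite{BDPP}.
\end{proof}

\end{document}
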